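# Symplectomorphism groups of del Pezzo surfaces and spaces of balls in $\mathbb{CP}^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every symplectic form on $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ with $n\le 8$, we show that the classifying space of the symplectomorphism group has the same integral homology and fundamental group as the corresponding moduli stack of complex surfaces. The two are weakly equivalent if $n\le 6$ or if the form is generic. This determines the homotopy type of the symplectomorphism group of the cubic surface, and the symplectic mapping class groups of all del Pezzo surfaces. We prove the same comparison for spaces of at most eight symplectic balls in $\mathbb{CP}^2$, with arbitrary capacities. For nine balls, infinitely many homotopy types occur.

## 1. Introduction

Let $X_n=\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$, with basis $L,E_1,\dots,E_n$ and $K=-3L+\sum E_i$. Let $\omega$ be a symplectic form with canonical class $K$ and cohomology class $a$. A subscript $h$ means "acting trivially on homology". Let $\mathfrak M(a)$ be the moduli stack of homologically marked complex structures on $X_n$ with canonical class $K$ for which $a$ is Kähler. As a space, it is the homotopy quotient of the set of these structures by $\mathrm{Diff}_h$. Choosing Kähler forms gives the monodromy map
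$$\mu:\mathfrak M(a)\longrightarrow B\mathrm{Symp}_h(X_n,\omega).$$

Let $\mathrm{Emb}(\delta)$ be the space of symplectic embeddings of $n$ disjoint balls of capacities $\delta=(\delta_1,\dots,\delta_n)$ into $\mathbb{CP}^2$, where a line has area $1$. Let $\mathrm{IEmb}(\delta)$ be its quotient by reparametrizations of the balls. We call $\delta$ *admissible* if these spaces are nonempty. Let $U_\delta\subset\mathrm{Conf}_n(\mathbb{CP}^2)$ be the set of configurations on whose blow-up the class $a_\delta=L-\sum\delta_iE_i$ is Kähler.

### Previous results

The map $\mu$ is an equivalence when $b_2\le2$, by Gromov [Gr], Abreu–McDuff [AM] and Abreu–Granja–Kitchloo [AGK]. For the groups with $n=2,3$ see [LP, AP]. For monotone forms the homotopy type is known up to $n=5$, by Evans [Ev], following Seidel [Se]. For the cubic surface ($n=6$), Keating–Smith–Wemyss [KSW, §8.4] record that even a splitting of the monodromy was unknown.

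Li–Li–Wu [LLW] divide rational surfaces with $c_1\cdot a>0$ into types $\mathbb A,\mathbb D,\mathbb E$. They compute $\pi_0\mathrm{Symp}_h$ in types $\mathbb A$ and $\mathbb D$. They reduce type $\mathbb E_k$ to the monotone $X_k$, $k=6,7,8$, and ask whether those groups are finitely generated.

Anjos–Kędra–Pinsonnault proved $\mathrm{IEmb}(\delta)\simeq U_\delta$ for $n\le4$ [AKP1] and for $\sum\delta_i<1$ [AKP2]. They conjectured such a description for all $n\le8$ [AKP1, Conjecture 1.7]. They also asked whether infinitely many homotopy types can occur as $\delta$ varies, and gave evidence for $n=9$ [AKP2, Question 2].

### New results

**Theorem A.** *Let $n\le8$ and let $\omega$ be arbitrary. Then $\mu$ is an isomorphism on integral homology and on fundamental groups. It is a weak homotopy equivalence if $n\le6$, or if $a\cdot\alpha\neq0$ for every class with $\alpha^2=-2$ and $K\cdot\alpha=0$.*

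For $4\le n\le 8$, the stack $\mathfrak M(-K)$ is the variety $\mathcal P_n$ of $n$ ordered points in general position modulo $\mathrm{PGL}_3$.

**Corollary.**

1. *For the monotone cubic surface, the identity component of $\mathrm{Symp}$ is weakly contractible, and $\pi_0\mathrm{Symp}$ is the orbifold fundamental group of the moduli space of smooth cubic surfaces.*
2. *For the monotone $X_k$, $k=6,7,8$, we have $\pi_0\mathrm{Symp}_h\cong\pi_1\mathcal P_k$ and $H_*(B\mathrm{Symp}_h;\mathbb Z)\cong H_*(\mathcal P_k;\mathbb Z)$.*
3. *Every rational surface with $c_1\cdot a>0$ of type $\mathbb E_k$ has $\pi_0\mathrm{Symp}_h\cong\pi_1\mathcal P_k$. In particular, this group is finitely presented.*

**Theorem B.** *For $n\le8$ and every admissible $\delta$, there is a map $U_\delta\to\mathrm{IEmb}(\delta)$ that is an isomorphism on integral homology and on fundamental groups. It is a weak homotopy equivalence if $n\le6$, or if any three capacities have sum less than $1$.*

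**Theorem C.** *Let $n=9$ and let $\delta$ be admissible. Let $r(\delta)$ be the number of classes $\alpha$ with $\alpha^2=-2$, $K\cdot\alpha=0$, $L\cdot\alpha>0$ and $a_\delta\cdot\alpha\le0$. Then*
$$r(\delta)-9\le b_1(\mathrm{IEmb}(\delta))\le r(\delta).$$
*The function $r$ is finite and unbounded. Both $\mathrm{IEmb}(\delta)$ and $\mathrm{Emb}(\delta)$ realize infinitely many homotopy types.*

We do not prove that the maps in Theorems A and B are weak equivalences in the remaining cases with $n=7,8$.

As in [AM, AGK], we stratify almost complex structures by their negative curves. Earlier comparisons use transitivity of a group action on each stratum, which fails once the strata have moduli. Instead, we contract a $(-1)$-curve chosen separately for each stratum, and use a double induction.

## 2. Curves and strata

In §§2–6, $X$ is $X_n$ with $n\le8$ or $S^2\times S^2$, so $K^2\ge1$. All almost complex structures are tamed by some symplectic form and have canonical class $K$. We use positivity of intersections, adjunction, Gromov compactness and transversality for simple curves without comment [MS].

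A class is *effective* if it is a nonnegative integer combination of classes of irreducible $J$-curves. If $A$ and $-A$ are both effective, then $A=0$.

Taubes's theorem and wall crossing [Ta, LL] give the following. If $A^2\ge K\cdot A$, then $A$ or $K-A$ has nonzero Gromov invariant. For every $J$, that class is represented through any $(A^2-K\cdot A)/2$ points.

**Lemma 2.1.**

(a) *If $A^2\ge K\cdot A$ and $K\cdot A<0$, then $A$ is effective. There is an anticanonical curve through any $K^2$ points.*

(b) *If $\Theta\ne0$ is effective and $\Theta\cdot(K+\Theta)\ge0$, then $K+\Theta$ is effective. If $-K-\Theta$ is also effective, then $\Theta=-K$.*

(c) *An irreducible curve $A$ with $K\cdot A\ge0$ is a component of an anticanonical curve, and is an embedded sphere with $A^2\le-2$.*

*Proof.* (a) Since $K\cdot(K-A)>0$, the class $K-A$ is not effective on a del Pezzo surface. Its invariant therefore vanishes.

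(b) Take $A=K+\Theta$. Then $K-A=-\Theta$ is not effective.

(c) An anticanonical curve through a point of $A$ must contain $A$. Since $A\ne-K$, part (b) gives $A\cdot(K+A)<0$. Now apply adjunction. ∎

We call the curves in (c) *bad*. By adjunction, every other irreducible curve of negative square is an embedded $(-1)$-sphere, called a *$(-1)$-curve*.

**Lemma 2.2.** *Let $K^2\ge3$. Distinct negative curves have intersection number at most $1$. If three negative curves meet pairwise, then $K^2=3$ and they are $(-1)$-curves with sum $-K$.*

*Proof.* Let $\Theta$ be $N_1+N_2$ with $N_1\cdot N_2\ge2$, or a pairwise meeting sum $N_1+N_2+N_3$. Choose an anticanonical curve through two points of $N_1$ and a point of $N_2\setminus N_1$. Since $-K\cdot N_i\le1$, it contains each $N_i$ in turn. Lemma 2.1(b) gives $\Theta=-K$. Hence $K^2=-\sum K\cdot N_i$ is at most the number of summands. ∎

**Lemma 2.3.** *Let $K^2\ge2$. If an irreducible curve with $A^2\ge0$ has a point of multiplicity $m\ge d:=-K\cdot A$, then $K^2=2$, $A=-K$ and $m=2$.*

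*Proof.* Adjunction gives $m(m-1)\le A^2-d+2$. With the Hodge index inequality, $d^2-2\le A^2\le d^2/K^2$. Thus $1\le d\le2$. The case $d=1$ violates $A^2\equiv d \pmod 2$. For $d=2$, equality holds throughout. ∎

Let $\mathcal M$ be the homotopy quotient of the space of all our $J$ by $\mathrm{Diff}_h(X)$. It classifies families of marked tame almost complex surfaces. Subsets of $\mathcal M$ always come from invariant sets of structures. We write $V^c$ for the integrable part of $V$.

The *type* $\tau(J)$ is the set of classes of bad curves. The effective monoid $\mathrm{Eff}_\tau$ is generated by $\tau$ and the classes in Lemma 2.1(a). The negative curves are its indecomposable elements of negative square. So $\tau$ determines all negative curve classes, and
$$\sigma\le\tau\iff\mathrm{Eff}_\sigma\subset\mathrm{Eff}_\tau$$
is a partial order. Let $S_\tau\subset\mathcal M$ be the stratum of type $\tau$, and put $c(\tau)=\sum_{A\in\tau}(-A^2-1)$. A *lower set* is a union of strata closed downward under this order.

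Say that $J_k\to J$ *softly* if the convergence is in $C^0$ with uniform $C^1$ bounds. Gromov compactness holds for such sequences, with $C^1$ convergence away from nodes ([IS] and elliptic regularity).

**Lemma 2.4.** *Each type has finitely many predecessors. Lower sets are open under soft convergence.*

*Proof.* Let $\omega$ tame a structure $J$ of type $\tau$. If $A\in\sigma\le\tau$, then $A$ and $-K-A$ are $J$-effective. Thus $\omega(A)\le\omega(-K)$, which leaves finitely many classes.

If $J_k\to J$ softly, the same area bound holds for the bad curves of $J_k$. By compactness, $\tau(J_k)\le\tau$ for large $k$. ∎

Consequently, any lower set can be built from any smaller one by adding one stratum at a time, through lower sets.

**Lemma 2.5.** *$S_\tau$ is a cooriented submanifold of real codimension $2c(\tau)$, transverse to the integrable locus.*

*Proof.* The structures for which all classes in $\tau$ are represented by embedded spheres $C_i$ form a cooriented submanifold of this codimension. Its normal space is the sum of the cokernels of the normal operators. Its points have type $\ge\tau$, so $S_\tau$ is open in it by Lemma 2.4.

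The integrable locus is smooth because $H^2(T_X)=0$. As in [AGK, §2], transversality means that $H^1(T_X)\to\bigoplus H^1(N_{C_i})$ is onto. The Serre dual of this map is the connecting homomorphism of
$$0\to\Omega^1\otimes K\to\Big(\sum_i\Omega^1(\log C_i)\Big)\otimes K\to\bigoplus_iK|_{C_i}\to0 .$$
A nonzero section of the middle term would, on a log resolution, embed the pullback of $-K$ in the logarithmic cotangent sheaf. But $-K$ is big by Riemann–Roch, and that sheaf has no big invertible subsheaf by the Bogomolov–Sommese theorem [EV, §6]. Hence the connecting map is injective. ∎

Finally, let $\mathcal M(a)$ consist of the $J$ tamed by a form in the symplectic class $a$. These forms constitute one $\mathrm{Diff}_h$-orbit [Mc2, LW], and those taming a given $J$ form a convex set. Hence $\mathcal M(a)\simeq B\mathrm{Symp}_h$.

Zhang's Nakai–Moishezon theorem says that, on $X_n$ with $n\le9$,
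$$\mathcal M(a)=\{J:\ a\cdot A>0\text{ for every negative }J\text{-curve }A\}.\tag{1}$$
See [Zh, Theorem 1.6], stated for tame $J$ in [AKP2, Theorem 2.2]. Zhang assumes a compatible form; one exists by [O]. Thus, for $n\le 8$, $\mathcal M(a)$ is a lower set, and $\mu$ is the inclusion $\mathcal M(a)^c\subset\mathcal M(a)$. Our main result is the following.

**Theorem D.** *For every nonempty lower set $V$, the inclusion $V^c\subset V$ is an isomorphism on integral homology and on $\pi_1$. It is a weak equivalence if $K^2\ge3$.*

## 3. Blowing down in families

Let $E$ be an exceptional class, and let $\mathcal M^E$ be the lower set where it is a $(-1)$-curve. Let $X'$ be the blow-down. Write $\mathcal X'\to\mathcal M'$ for its universal family, whose points are pairs $(J',x)$.

Call $J$ *standard* if it is integrable near $E$, and call $(J',x)$ standard if $J'$ is integrable near $x$. In families, the neighbourhoods are required to be locally uniform. The next lemma does not use $K^2\ge1$.

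**Lemma 3.1.**

(a) *Complex blow-down identifies the standard parts of $\mathcal M^E$ and $\mathcal X'$.*

(b) *A family over a disc in either space deforms to a standard family, with standard members remaining standard. The deformation is supported within distance $\varepsilon$ of $E$ or $x$, and tends softly to the constant deformation as $\varepsilon\to0$.*

(c) *The deformation can preserve given embedded curves meeting $E$ transversely at distinct points. In $\mathcal X'$, it can preserve one embedded curve, or two transverse ones, through $x$.*

*Proof.* (a) We check that tameness is preserved. Let $\omega$ tame a standard $J$. On $\mathcal O(-1)$ near $E$, let $\omega_1$ be the sum of the pullbacks of the flat form on $\mathbb C^2$ and of $\omega|_E$. This is a Kähler form, and $\omega-\omega_1=d\beta$ with $\beta=O(r)$, where $r$ is the distance to $E$.

Choose a cutoff $\chi$, equal to $1$ near $E$, with $|d\chi|\le\eta/r$. For small $\eta$, the form
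$$\omega-d(\chi\beta)=(1-\chi)\omega+\chi\omega_1-d\chi\wedge\beta$$
tames $J$. On the punctured ball, $\omega_1$ has a strictly plurisubharmonic potential tending to $-\infty$ at the origin. Replace it by its regularized maximum with $|z|^2-N$, for large $N$. This gives a taming form on $X'$.

Conversely, the same cutoff makes a taming form flat near $x$, and the usual Kähler blow-up applies.

(b) Identify a neighbourhood of $E$ with its normal bundle, complex linearly along $E$. Let $m_s$ be fibrewise dilation. The structures $J_s=m_s^*J$ extend smoothly to $s=0$, and all agree with $J$ along $E$. The limit is the structure defined by a real Cauchy–Riemann operator. Scaling its antilinear part to zero makes it integrable. If $J$ was integrable near $E$, so is this whole path.

Cut off the path in an $\varepsilon$-neighbourhood, interpolating linearly in the coordinate $J_s\mapsto(J+J_s)^{-1}(J-J_s)$. The change is $O(\varepsilon)$ in $C^0$ and bounded in $C^1$. Near a point, use dilations in a chart.

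(c) Choose the tubular neighbourhood so that the curves are fibres, or the chart so that they are linear. Every step then preserves them. ∎

Suppose softly open sets $V\subset\mathcal M^E$ and $\widetilde V\subset\mathcal X'$ have the same standard part. The lemma gives
$$V\simeq\widetilde V,\tag{2}$$
compatibly with inclusions and with integrable loci.

Every stratum $S_\sigma\subset\mathcal M^E$ contains a standard structure. To see this, let $V$ be the union of the strata of type $\le\sigma$. If $S_\sigma$ contained none, $V\setminus S_\sigma\subset V$ would be an equivalence. This contradicts the Thom isomorphism $H_{2c(\sigma)}(V,V\setminus S_\sigma)\cong H_0(S_\sigma)$.

Thus $\sigma$ has a blow-down type $\sigma'$, and $\mathrm{Eff}_{\sigma'}$ is the pushforward of $\mathrm{Eff}_\sigma$. A negative curve $N\subset X'$ passes through $x$ exactly when $N-E\in\mathrm{Eff}_\sigma$.

## 4. Choosing the curve to contract

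Let $C$ be the union of the bad curves. Call a $(-1)$-curve $E$ *good* if $E\cdot C\le1$, or if $E\cdot C=2$ and $E$ meets two disjoint bad curves. This depends only on the type.

**Proposition 4.1.** *Let $b_2(X)\ge3$. Either there is a good curve, or $K^2=1$ and $C$ is a configuration $4A_2$ of $(-2)$-curves in which some three of the chains span a nonprimitive sublattice.*

We first record a covering argument of classical type; compare [RS].

Let $(p,m)=(2,4)$ or $(3,3)$. Suppose $C_0\subset X$ consists of $m$ disjoint $A_{p-1}$ chains of $(-2)$-curves spanning a nonprimitive sublattice. Since $K^\perp$ is even, the saturation has index $p$, and its extra generator involves every chain. Thus $H_1(X\setminus C_0)=\mathbb Z/p$, and the associated cover restricts to the universal cover of each boundary lens space.

Fill in the cover by balls to get a closed manifold $\widehat X$. The pro-$p$ completion of $\pi_1(X\setminus C_0)$ is cyclic, hence equal to $\mathbb Z/p$. So $H_1(\widehat X;\mathbb F_p)=0$, and Euler characteristics give
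$$b_2(\widehat X)=p(\chi(X)-mp)+m-2.\tag{3}$$

**Lemma 4.2.** *$X_n$ does not contain $n$ disjoint $(-2)$-curves, four of which have sum divisible by $2$.*

*Proof.* For those four curves, (3) gives $b_2(\widehat X)=2n-8$. The others lift to $2n-8$ disjoint $(-2)$-spheres, so $\widehat X$ is negative definite. But $K$ is represented away from $C_0$, and lifts to a class of positive square. ∎

*Proof of Proposition 4.1.* There is always a $(-1)$-curve [Zh, §2]. Assume that none is good.

We use the following observation when $-K$ is nef. In that case the bad curves are the simple roots of an ADE system $\Psi\subset K^\perp$. An exceptional class $e$ that is nonnegative on them is a $(-1)$-curve. Indeed, write $e=A+Z$, where $A$ is irreducible, $K\cdot A=-1$, and $Z$ is a sum of bad curves. Then
$$-1\le A^2=-1-2e\cdot Z+Z^2$$
forces $Z=0$. So every exceptional class is $W(\Psi)$-conjugate to a $(-1)$-curve.

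**Case 1: $K^2\ge2$.** Contract a $(-1)$-curve $E$, using a standard structure of the same type. By Lemma 2.3, the bad curves meeting $E$ come from negative curves through $x$. Since $E$ is not good, Lemma 2.2 forces $K^2=2$ and
$$-K=2E+R_1+R_2+R_3,$$
where the $R_i$ are disjoint $(-2)$-curves. This divisor is nef, so every other bad curve is disjoint from it.

The same holds for every $E$. Thus all exceptional classes lie in the rational span of $K$ and the isolated bad curves. There are therefore seven isolated bad curves, and at least two different triples occur.

The sum over the symmetric difference of two triples is divisible by $2$. Since $K^\perp$ is even, this symmetric difference has four elements. This contradicts Lemma 4.2.

**Case 2: $K^2=1$ and $-K$ is not nef.** Take an anticanonical curve through a point on no negative curve. Write it as $Q+Z$, with $Q$ irreducible and $Q^2\ge0$. We have $Z\ne0$, so $Q$ is an embedded sphere by Lemma 2.1(b), and $Q\cdot Z=2$. A bad curve not contained in $Z$ is disjoint from $Q+Z$. Hence $Q\cdot C\le2$.

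Let $E$ be a $(-1)$-curve with $Q\cdot E=0$. Since it is not good, there is a sum $T$ of bad curves meeting $E$ of one of these kinds:

- one curve meeting $E$ at least twice;
- two curves meeting each other;
- three disjoint curves.

Put $\Theta=T+E$ in the first two cases, and $\Theta=T+2E$ in the third. Then $\Theta\cdot(K+\Theta)\ge0$, so
$$0\le Q\cdot(K+\Theta)=-2-Q^2+Q\cdot T .$$
Thus $Q^2=0$ and $Q\cdot T=2$. Let $H$ be the union of the bad curves meeting $Q$. We have shown that $H\cdot Q=2$, and that every such $E$ meets every component of $H$.

By [Mc1], $X$ is a blow-up of $\mathbb{CP}^2$ or of an $S^2$-bundle away from $Q$, and $Q$ is a fibre if $Q^2=0$. So there are exceptional classes $e\perp Q$. If $Q^2>0$, a curve representing $e$ contains a $(-1)$-curve orthogonal to $Q$, which is impossible. Hence $Q^2=0$.

Call the union of representatives of $e$ and $Q-e$ a *fibre*. The components of the fibres are negative curves and span $Q^\perp$. A curve orthogonal to $Q$ that meets a fibre is one of its components.

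Suppose a fibre contains two $(-1)$-curves. Both meet every component of $H$. So $H$ is irreducible, meets each of them once, and misses the other components, and both have multiplicity one. Each then meets just one other component of the fibre, once, and is good.

So each fibre has a single $(-1)$-curve $E$. The equations $K\cdot Q=-2$ and $H\cdot Q=2$ show that $E$ has multiplicity two and $H\cdot E=1$. The other components are $(-2)$-curves missing $H$. Since $E$ is not good and $Q^\perp$ is semidefinite, $E$ meets two of them, $R$ and $R'$. Semidefiniteness then forces the fibre to be $2E+R+R'$.

The pairs $R,R'$ form an orthogonal rational basis of $Q^\perp/Q$. This lattice has rank $7$, a contradiction.

**Case 3: $K^2=1$ and $-K$ is nef.** The $(-1)$-curves are the classes $E=-K+\alpha$, where $\alpha$ is a root of $K^\perp\cong E_8$ that is nonnegative on all bad curves.

If $\alpha\in\Psi$, then $-\alpha$ is the highest root of a component. For a component of type $D$ or $E$ this would give $E\cdot C=1$. So all components of $C$ are chains, and such an $E$ meets precisely the ends of one chain (twice, for an $A_1$).

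If $\alpha\notin\Psi$, then $E$ meets each chain at most once. It therefore meets at least three chains. If it meets the $j$-th curve of an $A_{k-1}$ chain, the projection of $\alpha$ to that chain has square $-j(k-j)/k\le-\tfrac12$. Since $\alpha^2=-2$, meeting four or more chains forces exactly four, all of type $A_1$.

Suppose $E$ meets exactly three, in curves $R_1,R_2,R_3$. Then $K+2E+R_1+R_2+R_3$ is an exceptional class. Among bad curves it pairs nontrivially exactly with the neighbours of the $R_i$, with value $1$. So it is a $(-1)$-curve, and it meets either the two ends of one chain or three chains. In the first case, $E$ meets the middle of an $A_3$ and two $A_1$'s. In the second, the projection bound forces three $A_2$'s.

In each of these cases the squares of the projections sum to $-2$. Hence $\alpha$ lies in the rational span of the chains it meets.

The $A_3$ case is impossible. The sum of the two ends of that chain would pair evenly with all bad curves and all the roots $\alpha$ above, hence with all of $E_8$. By unimodularity, half of it would be a vector of $E_8$ of square $-1$.

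Every root outside $\Psi$ therefore lies in the span of four $A_1$'s or of three $A_2$'s. Since $E_8$ is irreducible, $C$ is $8A_1$ or $4A_2$. Lemma 4.2 excludes $8A_1$. In the case $4A_2$, a root outside $\Psi$ exhibits a nonprimitive triple. ∎

In the $4A_2$ case, let $C_1+C_2$ be the chain complementary to that triple, and choose $E=-K-C_1-C_2$. It meets each of $C_1,C_2$ once and misses the other chains. After contracting $E$, the curves $C_1,C_2$ become $(-1)$-curves $N_1,N_2$ with $N_1\cdot N_2=2$.

**Lemma 4.3.** *Over the blow-down stratum, the sets $N_1\cap N_2$ form a trivial double cover.*

*Proof.* For every structure in that stratum, $N_1\cup N_2$ is disjoint from the three $A_2$ chains. Their triple cover has $b_2=4$ by (3). If it were trivial over $N_1\cup N_2$, it would contain six spheres with nondegenerate intersection matrix. So it is nontrivial there.

In particular, $N_1\cup N_2$ is not simply connected, and the curves meet transversely at two points $x_0,x_1$. Go from $x_0$ to $x_1$ in $N_1$ and return in $N_2$. This loop has monodromy $\pm1$ in $\mathbb Z/3$, where a generator is fixed by the marking. Interchanging the points reverses the sign, so the points are canonically ordered. ∎

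## 5. Comparing the strata

Write $h_*(Y)=H_*(Y,Y^c)$. For $V'\subset V$, let $h_*(V,V')$ be the homology of the cone of $C_*(V^c,V'^c)\to C_*(V,V')$. If two lower sets differ by one stratum $S_\sigma$, Lemma 2.5 and the Thom isomorphism give
$$h_j(V,V')\cong h_{j-2c(\sigma)}(S_\sigma).\tag{4}$$

**Proposition 5.1.** *For every type, $h_*(S_\tau)=0$. If $K^2\ge3$, then $S_\tau^c\subset S_\tau$ is a weak equivalence.*

*Proof.* We induct on $b_2$. For $b_2\le2$, both spaces are the classifying space of the homologically trivial automorphism group of $\mathbb{CP}^2$ or of a Hirzebruch surface [Gr, AM, AGK].

Let $b_2\ge3$. We prove $h_i(S_\tau)=0$ for all $\tau$ at once, by a second induction on $i$. For $i<0$ there is nothing to prove.

Given $\tau$, choose a good curve $E$, or the curve specified above in the $4A_2$ case. Let $\tau'$ be the blow-down type. Let $N_1,\dots,N_m$, with $0\le m\le2$, be the images of the bad curves meeting $E$. They are negative curves, and $c(\tau)=c(\tau')+m$. Put
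$$\widetilde V=\{(J',x):\tau(J')\le\tau'\},\qquad \widetilde W=\{(J',x):\tau(J')=\tau',\ x\in N_k\text{ for all }k\}.$$

The map $\widetilde W\to S_{\tau'}$ is a bundle whose fibre is $X'$, a sphere, a point, or two points. Its monodromy on homology is trivial; in the last case this is Lemma 4.3. The first induction and the Serre spectral sequence give $h_*(\widetilde W)=0$. Since $\widetilde W$ is a closed cooriented submanifold of $\widetilde V$, transverse to the integrable locus,
$$h_*(\widetilde V,\widetilde V\setminus\widetilde W)=0 .$$

Both sets in this pair are softly open, by compactness. By the end of §3, they correspond to lower sets $V'\subset V\subset\mathcal M^E$. Explicitly, $V$ consists of the types with $\sigma'\le\tau'$, and $V\setminus V'$ of those with $\sigma'=\tau'$ and every $N_k-E$ effective. By (2), $h_*(V,V')=0$.

Every type $\sigma$ in $V\setminus V'$ satisfies $\sigma\ge\tau$, since all classes of $\tau$ are $\sigma$-effective. Each negative curve through $x$ adds $1$ to $c$ on blowing up, and any other new bad curve adds at least $1$. Hence $c(\sigma)>c(\tau)$ unless $\sigma=\tau$.

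So $V''=V'\cup S_\tau$ is a lower set. With $j=i+2c(\tau)$, there is an exact sequence
$$h_{j+1}(V,V'')\to h_j(V'',V')\to h_j(V,V')=0 .$$
By (4), the middle group is $h_i(S_\tau)$. Filter $V$ from $V''$ one stratum at a time. The contributions to the left group are $h_{j+1-2c(\sigma)}(S_\sigma)$, in degrees at most $i-1$. They vanish by the second induction. Hence $h_i(S_\tau)=0$.

Now let $K^2\ge3$. By Lemma 2.2, the negative curves of every $J'\in S_{\tau'}$ form a normal crossing configuration, whose incidences are determined by $\tau'$. Consider the pairs $(J',x)$ for which the negative curves through $x$ are exactly $N_1,\dots,N_m$. By isotopy extension, they form a fibre bundle over $S_{\tau'}$.

By Lemma 2.3, this bundle and $S_\tau$ have the same standard part. The deformations of Lemma 3.1(c) preserve the bad curves and the $N_k$, so by Lemma 2.4 they preserve both spaces. The bundle is therefore weakly equivalent to $S_\tau$. Its restriction to $S_{\tau'}^c$ is $S_\tau^c$, and the induction on $b_2$ completes the proof. ∎

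Adding strata one at a time, (4) proves the homology assertion of Theorem D.

Each addition is also a homotopy pushout along the normal sphere bundle of the stratum. By Lemma 2.5, this bundle restricts to the normal sphere bundle of its integrable part. Proposition 5.1 therefore proves the weak equivalence for $K^2\ge3$.

## 6. Fundamental groups for $n=7,8$

It suffices to treat the open stratum $S_\varnothing$. Indeed, $\pi_1V$ is the quotient of $\pi_1S_\varnothing$ by one meridian for each component of each stratum in $V$ with $c=1$. The same holds for $V^c$, and the components correspond by Proposition 5.1.

Let $B$ be the open stratum for $X_{n-1}$. In this section $K$ is the canonical class of $X_{n-1}$, and its $(-1)$-curves are called *lines*. For $J\in B$, define $\Delta_J$ as follows.

- If $n=7$, it is the union of the $27$ lines.
- If $n=8$, it is the union of the $56$ lines and the set $\Sigma_J$ of singular points of anticanonical curves.

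Put $T=\{(J,x):x\notin\Delta_J\}$, with projection $f:T\to B$. Singular anticanonical curves are unions of spheres, and compactness shows that $T$ is softly open. By Lemma 2.3 and (2), $T$ is equivalent to the open stratum for $X_n$. We must show that $\pi_1T^c\cong\pi_1T$.

Two lines meet at most once, except for the pairs $l+l'=-K$ when $n=8$, which have $l\cdot l'=2$. Let $Z\subset B$ be the locus where three lines are concurrent or two are tangent. Perturbations of $J$ vary the jets of distinct lines independently. So $Z$ is a finite union of closed submanifolds of codimension $2$, meeting in codimension at least $4$.

The set $Z^c$ is a proper analytic subset of $B^c=\mathcal P_{n-1}$. For tangencies this is clear. For triple points it follows from Lemma 2.5, since blowing up a triple point gives $c\ge3$.

**Lemma 6.1.** *The family of pairs $(X_{n-1},\Delta_J)$ is locally a topological product near every point other than a triple point or tangency of lines. Hence $f$ is a fibre bundle over $B^\circ=B\setminus Z$.*

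*Proof.* The second statement follows from the first by the isotopy extension theorem for stratified sets [Sie, §6]. Only points of $\Sigma_J$ need an argument, so let $n=8$.

A singular anticanonical curve is either a pair $l\cup l'$ or a sphere with exactly one node or ordinary cusp. Two such curves cannot share a singular point, because $K^2=2$. Since a line meets $-K$ once, $\Sigma_J$ meets the lines only at the points of the sets $l\cap l'$, and no third line passes through these. By compactness, $\Sigma_J$ near one of its points is traced by the deformations of the corresponding curve.

Irreducible rational anticanonical curves are automatically regular, since $c_1=2$ exceeds their number of critical points [We]. They form real two-dimensional families depending smoothly on $J$.

*Nodes.* The normal bundle has degree zero, so a nonzero normal deformation vanishes nowhere. Thus the position of the node is an immersion of the family.

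*Cusps.* In suitable coordinates the curve is $u_0(z)=(z^2,z^3)+O(|z|^4)$ [MW]. Its deformations modulo reparametrization are
$$\xi_b=du_0(b/z)=(2b,3bz)+O(|z|^2),\qquad b\in\mathbb C.$$
Indeed, these are bounded solutions of the linearized equation, and they have the required dimension. Use $b$ as a coordinate on the family. The map $(b,z)\mapsto\partial u_b(z)$ has invertible derivative $(2z,3b)$ at the origin. So for each nearby $J$, exactly one nearby curve is cuspidal.

Let $u$ be a nearby nodal curve, and translate $z$ so that $u(s)=u(-s)$. Use affine coordinates centred at $u(0)$ in which $J(0)=i$. The equation is $\bar\partial u=q(u)\overline{\partial u}$, with $q(0)=0$.

Let $c_k$ be the Taylor coefficient of $z^k$ in $u$. The nonholomorphic coefficients of orders two and three are $O(|c_1|^2)$ and $O(|c_1|)$ respectively. So $u(s)=u(-s)$ gives $c_1=-c_3s^2+O(|s|^4)$. In the basis $c_2,c_3$,
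$$du(\pm s)w=(\pm2sw,\ 2s^2w)+O(|s|^3|w|).$$

Let $\xi$ be a variation of $u$ close to $\xi_b$. The velocity $v$ of the node is determined by
$$v=\xi(s)+du(s)w_+=\xi(-s)+du(-s)w_- .$$
As $u\to u_0$, we have $\xi(s)-\xi(-s)=(0,6bs)+o(|s|)$. Solving gives $sw_+\to-3b/2$, and hence $v\to(-b,0)$.

The singular point is therefore a continuous function of the parameter whose derivative, off one point, is close to $b\mapsto(-b,0)$. So $\Sigma_J$ is a graph over the first coordinate, depending continuously on $J$.

*Transverse pairs.* Let $l\cap l'=\{x_0,x_1\}$. The curves singular near $x_0$ arise by smoothing $x_1$. By gluing [Sik], they form a disc with parameter $t$, depending continuously on $J$, where $t=0$ gives $l\cup l'$.

Near $x_0$, each curve has a branch $A_t$ close to $l$ and a branch $A'_t$ close to $l'$. For $t\ne t'$, the intersections $A_t\cap A'_{t'}$ and $A'_t\cap A_{t'}$ use up the intersection number $2$. Thus $A_t\cap A_{t'}=A'_t\cap A'_{t'}=\varnothing$.

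The map $(t,t')\mapsto A_t\cap A'_{t'}$ is therefore continuous and injective, hence a chart by invariance of domain. In this chart, $\Delta_J=\{tt'(t-t')=0\}$. ∎

Every $\Delta_J$ is a countable union of surfaces and points. So $f$ is a submersion with connected fibres. Fix a base point in $B^\circ\cap B^c$ and let $F$ be its fibre. Let $\Phi^c$ and $\Phi$ be the homotopy fibres of $T^c\to B^c$ and $T\to B$. We have maps $F\to\Phi^c\to\Phi$.

A class in $\pi_k(\Phi,F)$ is a disc in $T$ together with a nullhomotopy of its projection. It therefore comes from $\pi_k(T|_D,F)$ for a map of a disc $D\to B$, which may be taken in general position. The same holds for $\Phi^c$.

**Lemma 6.2.** *The group $\pi_1F$ surjects onto $\pi_1\Phi^c$ and onto $\pi_1\Phi$.*

*Proof.* This is Nori's argument [No]. A generic $2$-disc $D$ meets $Z$ in finitely many points. Over their complement $f$ is a bundle, and the fundamental group of its total space is generated by $\pi_1F$ and lifts of meridians. Choose the lifts along local sections of $f$ at the deleted points. They then die in $T|_D$. ∎

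**Lemma 6.3.** *If $n=7$, the pair $(\Phi,F)$ is $2$-connected.*

*Proof.* Take a generic disc $D\to B$ of any dimension, centred at the base point. By Lemma 2.2, no four lines are concurrent. So the lines sweep out a normal crossing arrangement in $X_6\times D$ with at most triple intersections. All its strata submerse onto $D$, except the triple strata, which embed.

Perturb $|t|^2$ on $D$ to be Morse on the triple strata. Apply stratified Morse theory for complements [GM, Part I] to its pullback, starting from a small sublevel set, which is equivalent to $F$. All further critical points lie on triple strata.

At such a point, the differential is nonzero on each of the three normal planes, because each pairwise intersection submerses onto $D$. The normal Morse datum is thus the product of three pairs
$$(\mathbb R^2\setminus0,\ \text{half-plane})\simeq(S^1,\mathrm{pt}).$$
This product has one relative cell, of dimension three. So $T|_D$ is obtained from $F$ by attaching cells of dimension at least three. ∎

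**Lemma 6.4.** *If $n=8$, the map $\pi_1F\to\pi_1\Phi$ is injective.*

*Proof.* Delete from $B$ the set where components of $Z$ meet. It has codimension at least $4$, so this does not change $\pi_1\Phi$. Now $Z$ is smooth. Put $\Gamma=\pi_1F$ and $T_Z=f^{-1}(Z)$.

*Step 1: meridians of $T_Z$ act trivially on $\Gamma$.* This property is locally constant along $T_Z$. By Lemma 6.1, the monodromy is supported in a small ball around the triple point or tangency. It suffices to show that $\Gamma$ is generated by loops outside that ball.

For a triple point, the local model is three complex lines moved into general position. The local group is $\mathbb Z^3$, generated by meridians at the boundary.

For tangencies, we first show that the locus where a given pair $l,l'$ is tangent is connected. Choose a basis in which $l=L-E_1-E_2$ and $l'=2L-E_3-\dots-E_7$. Enlarge the locus by allowing bad curves, keeping $l,l'$ and the $E_i$ embedded. This adds a subset of codimension at least $2$.

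By Lemma 3.1, the enlarged locus is equivalent to the space of tame structures on $\mathbb{CP}^2$ with a smooth conic, a tangent line, and seven distinct points on these curves away from the tangency. The space of structures with a smooth conic is connected, since five points with no three collinear determine a unique smooth conic [Gr]. The remaining choices form a connected fibre. This proves connectedness.

So it suffices to check one meridian. Take an integrable family in which the line and the conic become tangent transversely. Perturb it away from a neighbourhood of $l\cup l'$ to remove other degeneracies. Near the tangency, $\Delta_J$ is then a holomorphic family of reduced plane curves, with $\Sigma_J$ the ramification curve of the anticanonical map. By Zariski–van Kampen, the local group is generated in a transverse disc near the boundary. This proves Step 1.

*Step 2: extending the fibrewise fundamental group.* Let $P^\circ\to B^\circ$ be the fibrewise $1$-truncation of $f$. Its fibre is $K(\Gamma,1)$. Let $S\to Z$ be the normal circle bundle. For $z\in Z$, consider the space of sections of $P^\circ$ over the circle $S_z$.

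A point of $f^{-1}(z)$ determines such a section, namely its meridian. Since $f^{-1}(z)$ is connected, these sections lie in one component $P_z$. By Step 1, $P_z$ is equivalent to the component of a central element in the free loop space of $K(\Gamma,1)$. So evaluation at any point of $S_z$ is an equivalence $P_z\to K(\Gamma,1)$.

The $P_z$ form a fibration $P_Z\to Z$. We obtain maps between the homotopy pushouts of the rows of
$$\begin{array}{ccccc}
T|_{B^\circ}&\leftarrow&T_Z\times_ZS&\to&T_Z\\
\downarrow&&\downarrow&&\downarrow\\
P^\circ&\leftarrow&P_Z\times_ZS&\to&P_Z\\
\downarrow&&\downarrow&&\downarrow\\
B^\circ&\leftarrow&S&\to&Z .
\end{array}$$
Call these maps $T\to P\to B$. Both lower squares are homotopy cartesian, so the homotopy fibre of $P\to B$ is $K(\Gamma,1)$. The composite $F\to\Phi\to K(\Gamma,1)$ is the identity on $\Gamma$. ∎

*End of the proof of Theorem D.* By Lemmas 6.2–6.4, $\pi_1\Phi^c\cong\pi_1\Phi$ in both cases. Compare the long exact homotopy sequences of $T^c\to B^c$ and $T\to B$.

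For $n=7$, the map $B^c\to B$ is a weak equivalence by §5, and $\pi_2\Phi^c\to\pi_2\Phi$ is onto by Lemma 6.3. Hence $T^c\to T$ is bijective on $\pi_1$ and onto on $\pi_2$.

For $n=8$, it follows that $B^c\to B$ is bijective on $\pi_1$ and onto on $\pi_2$. The five lemma gives $\pi_1T^c\cong\pi_1T$. ∎

## 7. Proofs of Theorems A and B

*Theorem A.* Apply Theorem D to $\mathcal M(a)$. If $a$ vanishes on no root, the form has type $\mathbb A$, and $\mathrm{Symp}_h$ is connected [LLW]. Both spaces are then simply connected, and Whitehead's theorem applies. ∎

*Corollary.* Part 2 is Theorem A for $a=-K$. The comparison is equivariant for the Weyl group, which acts by changing the marking. Taking homotopy quotients identifies $B\mathrm{Symp}$ of the cubic surface with the moduli stack of smooth cubics. That stack is aspherical by Allcock [Al], which gives part 1. Part 3 follows from part 2 and the reduction in [LLW] of type $\mathbb E_k$ to the monotone $X_k$. ∎

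*Theorem B.* Let $\mathcal N\subset\mathcal M$ be the set where all the $E_i$ are $(-1)$-curves, and put $V=\mathcal N\cap\mathcal M(a_\delta)$. The Lalonde–Pinsonnault correspondence ([LP], [AKP1, §2]) gives
$$\mathrm{IEmb}(\delta)/\!\!/\mathrm{Symp}(\mathbb{CP}^2)\simeq V.\tag{5}$$
It is realized by choosing a tame structure that is standard on the balls and blowing up their centres. Under (5), the projection to $B\mathrm{Symp}(\mathbb{CP}^2)\simeq B\mathrm{PGL}_3$ is therefore the blow-down of §3.

Also $V^c=U_\delta/\!\!/\mathrm{PGL}_3$. Taking homotopy fibres over $B\mathrm{PGL}_3$ defines the map $U_\delta\to\mathrm{IEmb}(\delta)$. Up to homotopy, it is a map of principal $\mathrm{PGL}_3$-bundles over $V^c\to V$. Theorem D gives the homology isomorphism, and the weak equivalence for $n\le6$.

For fundamental groups, use the exact sequence
$$\pi_2V\to\mathbb Z/3\to\pi_1\mathrm{IEmb}(\delta)\to\pi_1V\to1$$
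and its analogue for $V^c$. The first map factors through the spherical classes in $H_2(V)$. By Hopf's theorem, these form the kernel of $H_2(V)\to H_2(\pi_1V)$. Theorem D identifies this kernel with the one for $V^c$. So the two images in $\mathbb Z/3$ agree, and the fundamental groups are isomorphic.

Finally, suppose any three capacities have sum less than $1$, and order them decreasingly. A root $\alpha$ with $L\cdot\alpha>0$ is a nonnegative combination of the $E_i-E_{i+1}$ plus a positive multiple of $L-E_1-E_2-E_3$. So it has positive area. By Lemma 2.5, the complement of $U_\delta$ in $\mathrm{Conf}_n(\mathbb{CP}^2)$ has complex codimension at least two. Both spaces are then simply connected, and Whitehead's theorem applies. ∎

## 8. Nine balls

*Proof of Theorem C.* Define $V\subset\mathcal N$ as in §7, now with $n=9$. Lemma 3.1 gives $\mathcal N\simeq\mathrm{Conf}_9(\mathbb{CP}^2)/\!\!/\mathrm{PGL}_3$. This space is simply connected with $b_2=9$. By (5), $b_1(V)=b_1(\mathrm{IEmb}(\delta))$.

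The roots are the classes
$$E_i-E_j-mK,\qquad \pm(L-E_i-E_j-E_k)-mK\qquad(m\in\mathbb Z).$$
They form a single orbit of the affine Weyl group $W$ of type $\widetilde E_8$. From the list, $L\cdot\alpha>0$ is equivalent to $E_i\cdot\alpha\ge0$ for all $i$. Since $a_\delta\cdot K<0$, the number $r(\delta)$ is finite.

Let $D_\alpha\subset\mathcal M$ be the cooriented submanifold of codimension $2$ where $\alpha$ is represented by an embedded sphere. We claim that $D_\alpha\cap\mathcal N$ is nonempty and connected when $L\cdot\alpha>0$.

Off a subset of codimension at least $2$ in $D_\alpha$, every other simple sphere has $c_1\ge1$. There, a stable curve in an exceptional class has the form $e=A+m\alpha$, with $A$ simple and $m\ge0$. If $e\cdot\alpha\ge0$, then
$$-1\le A^2=-1-2m\,e\cdot\alpha-2m^2$$
forces $m=0$. So $e$ is a $(-1)$-curve.

This applies to $E_1,\dots,E_9$. It also applies to $E_1',\dots,E_7',E_9'$, in a basis where $\alpha=E_8'-E_9'$. By Lemma 3.1, the part of $D_\alpha$ where the latter classes are $(-1)$-curves is equivalent to an $S^2$-bundle over $\mathrm{Conf}_8(\mathbb{CP}^2)/\!\!/\mathrm{PGL}_3$. This is nonempty and connected, and the claim follows.

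All negative curves on $X_9$ are embedded spheres [Zh, §4]. In a generic family of dimension at most $3$, no simple sphere has $c_1<0$, and each member has at most one simple sphere with $c_1=0$. By (1), such a family in $\mathcal N$ leaves $V$ exactly along the $r(\delta)$ submanifolds $D_\alpha$ with $a_\delta\cdot\alpha\le0$.

Within the family, these submanifolds are disjoint. They are also closed: a limit of $\alpha$-spheres must cover a single sphere with $c_1=0$, and $\alpha$ is primitive. Intersection numbers therefore give $H_2(\mathcal N,V)\cong\mathbb Z^{r(\delta)}$. The exact sequence
$$H_2(\mathcal N)\to\mathbb Z^{r(\delta)}\to H_1(V)\to0$$
proves the two inequalities.

To see that $r$ is unbounded, take a class $a_0$ with small, strictly decreasing capacities. It is positive on all positive roots. For $w\in W$, the class $wa_0$ is symplectic, so after rescaling it equals $a_\delta$ for an admissible $\delta$ [LL]. It is negative on exactly $\ell(w)$ positive roots, where $\ell$ is Coxeter length. Only $36$ positive roots have $L\cdot\alpha=0$. Thus $r(\delta)\ge\ell(w)-36$, which is unbounded because $W$ is infinite.

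Finally, the fibre of $\mathrm{Emb}(\delta)\to\mathrm{IEmb}(\delta)$ is equivalent to $U(2)^9$. So $b_1(\mathrm{Emb}(\delta))$ is also finite and unbounded. ∎
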